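\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb}
\usepackage{latexsym}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Claim}{Claim}[Theorem]
\numberwithin{equation}{section}

\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\QQ}{{\mathbb{Q}}}
\newcommand{\RR}{{\mathbb{R}}}
\newcommand{\CC}{{\mathbb{C}}}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\oL}{\overline{L}}
\newcommand{\oH}{\overline{H}}
\newcommand{\oN}{\overline{N}}
\newcommand{\oE}{\overline{E}}
\newcommand{\oG}{\overline{G}}
\newcommand{\oT}{\overline{\Theta}}
\newcommand{\oO}{\overline{\mathcal{O}}}
\newcommand{\hgen}{\widehat{h}_{\eta}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Gal}{\operatorname{Gal}}
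\newcommand{\ess}{\operatorname{ess}}
\newcommand{\Proof}{{\sl Proof.}\quad}
\newcommand{\QED}{{\unskip\nobreak\hfil\penalty50\quad\null\nobreak\hfil
{$\Box$}\parfillskip0pt\finalhyphendemerits0\par\medskip}}

\begin{document}

\title[Regulators of specialized sections]
{Regulators of specialized sections \\ of a family of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Zhang conjectured that the regulators of the specializations of a group of
sections of a simple abelian scheme of relative dimension at least two over a
curve stay away from zero. We prove this for every group of sections of an
isotrivial family without real multiplication. For a non-isotrivial family
with real multiplication, we use the arithmetic Hodge index theorem to
determine exactly the groups for which it holds.
\end{abstract}

\maketitle

\section*{Introduction}
\renewcommand{\theTheorem}{\Alph{Theorem}}

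Ullmo \cite{Ul} and Zhang \cite{ZhE} proved that a curve of genus at least two
in an abelian variety has only finitely many points of sufficiently small
N\'eron-Tate height. Zhang \cite[\S 4]{ZhI} then proposed an extension in which
the abelian variety moves and the height is replaced by a regulator.
Let $A \to S$ be a polarized abelian scheme of relative dimension $g$ over a
smooth connected curve over $\Qbar$, and let $\Lambda \subset A(S)$ be a free
abelian group with a basis $s_1, \ldots, s_m$. Using the N\'eron-Tate pairing
of the fiber $A_t$, set
\[
h_{\Lambda}(t) = \det\bigl( \langle s_i(t), s_j(t) \rangle \bigr)
\qquad (t \in S(\Qbar)).
\]
His conjecture says that, if the geometric generic fiber is simple and
$g \geq 2$, then
\begin{equation}
\tag{Z}
\text{there is $c > 0$ with $h_{\Lambda}(t) \geq c$
for all but finitely many $t \in S(\Qbar)$.}
\end{equation}

We study (Z) for isotrivial families and for families with endomorphisms.
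After passing to a finite cover of $S$, every endomorphism of the geometric
generic fiber lies in $\End(A)$, and an isotrivial family is constant.
We say that $A$ has {\em real multiplication} if $\End(A) \otimes \QQ$ contains
a totally real field of degree $g$. An element of $A(S) \otimes \RR$ is called
{\em pure} if it is not a combination of constant sections and is fixed by a
primitive Rosati-symmetric idempotent of $\End(A) \otimes \RR$.
Our result is the following.

\begin{Theorem}[cf. Theorem~\ref{theorem:main}]
Assume that the geometric generic fiber of $A \to S$ is simple
and that $g \geq 2$.
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item
If $A$ is constant and has no real multiplication,
then \textup{(Z)} holds for every $\Lambda$.
\item
If $A$ is not constant and $\Lambda \otimes \RR$ has no pure element,
then \textup{(Z)} holds.
\item
Suppose that $A$ has real multiplication. If $A$ is constant and $\End(A)$ is
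not commutative, suppose also that $\Lambda$ has no non-zero constant section.
Then \textup{(Z)} holds if and only if $\Lambda \otimes \RR$ has no pure element.
\end{enumerate}
In \textup{(a)} and \textup{(b)} we even have
$h_{\Lambda}(t) \geq c\, h(t)^r$ for all but finitely many $t$, where
$h \geq 1$ is a Weil height on $S$ and $r$ is the rank of $\Lambda$ modulo
constant sections.
\end{Theorem}

If $\End(A) \otimes \QQ$ is a field with maximal totally real subfield $F$,
then $\Lambda \otimes \RR$ has a pure element exactly when
$\Lambda \otimes \QQ$ contains $Fs$ for a non-constant $s$
(Corollary~\ref{cor:main}). By (c), such groups have to be excluded from the
conjecture when $[F:\QQ] = g$. We do not settle the whole conjecture.
Besides the case set aside in (c), we leave open the non-constant families
without real multiplication for which $\Lambda \otimes \RR$ has a pure element.
In particular, we prove nothing about non-constant families with
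$\End(A) = \ZZ$.

For $m = 1$, part (a) is the theorem of Ullmo and Zhang. For $r = 1$, it is a
form of ``Mordell-Lang plus Bogomolov'', due to Poonen \cite{Po} and
Zhang \cite{ZhD}. For larger $r$, the finiteness of the zeros of $h_{\Lambda}$
is a problem of Zilber-Pink type, solved for constant families by Habegger and
Pila \cite{HP}. Versions with small height were obtained for powers of an
elliptic curve by Viada \cite{Vi} and Galateau \cite{Ga}.
The closest earlier work is that of DeMarco and Mavraki \cite{DM}, who proved
an analogue of (Z) for fibered powers of an elliptic surface.

Our proof of (b) follows their plan: we attach an adelic line bundle to a
section with real coefficients, and the arithmetic Hodge index theorem gives
an equality of Betti forms. As in \cite{DM} and in K\"uhne \cite{Ku}, we exclude
this equality by the device of Andr\'e, Corvaja and Zannier \cite[\S 5]{ACZ},
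which separates holomorphic from anti-holomorphic variables.
Those arguments start from a product of elliptic curves. Here $A$ is simple,
the decomposition exists only over $\RR$, and its factors have any dimension.
Real homomorphisms were used for height inequalities by Habegger \cite{Ha} and
Ge \cite{Ge}, and the heights given by real idempotents appear in
Kawaguchi and Silverman \cite{KS}. For (a), we compare a point with its Galois
conjugates, as in \cite{Po} and \cite{ZhD}.

The paper is arranged as follows. In \S 1, we introduce real sections.
In \S 2, we prove a rigidity property of their Betti forms.
In \S 3, we express the existence of small specializations by an arithmetic
intersection number. In \S 4, we bound the distance from a point of a curve to
a Mordell-Weil group. The main theorem is proved in \S 5.

\medskip
\section{Real sections}
\renewcommand{\theTheorem}{\arabic{section}.\arabic{Theorem}}

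This section fixes the notation and collects some linear algebra.
The geometric generic fiber of $\pi : A \to S$ is simple of dimension
$g \geq 2$. Our assertions do not change when $S$ is replaced by a finite cover
or by a dense open set. We therefore assume that all geometric endomorphisms
lie in $\End(A)$, and that either $A = A_0 \times S$ is constant or $A$ has
trace zero over every finite cover of $S$. We also assume that $S$ is affine,
that $S(\CC)$ is covered by the disk, and that all the data are defined over a
totally imaginary number field $K \subset \CC$.

Let $\Theta$ be a symmetric, rigidified, relatively ample line bundle which
defines the N\'eron-Tate pairings. The pairing is positive definite on
$A_t(\Qbar) \otimes \RR$, and we write $|\cdot|$ for its norm.
Let $h \geq 1$ be a Galois invariant Weil height of degree one on the smooth
completion $C$ of $S$.

Elements of $M = A(S) \otimes \RR$ are called {\em real sections}.
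Let $M_0 \subset M$ be the span of the constant sections if $A$ is constant,
and $M_0 = 0$ otherwise. The N\'eron-Tate height $\hgen$ of the generic fiber
is a positive definite quadratic form on $M/M_0$ (\cite[Chapter~6]{La}).
Fix a finite dimensional subspace of $M$ with a norm $\Vert\cdot\Vert$.
Silverman's theorems \cite[Theorems A and B]{Si}, applied to the entries of a
Gram matrix, give
\begin{equation}
\label{eqn:silverman}
|\xi(t)| = O\bigl( \Vert\xi\Vert\, h(t)^{1/2} \bigr), \qquad
\lim_{h(t) \to \infty} \frac{|\xi(t)|^2}{h(t)} = \hgen(\xi)
\end{equation}
on this subspace, and the limit is uniform for $\Vert\xi\Vert \leq 1$.

Put $D = \End(A) \otimes \RR$, and let $\dagger$ be the Rosati involution.
The algebra $D$ acts on $M$, on $A_t(\Qbar) \otimes \RR$, and faithfully on
$V = H_1(A_t(\CC), \RR)$. The involution is the adjoint for the N\'eron-Tate
pairing, and also for the Riemann form $\psi$ and the associated inner product
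on $V$. A {\em projector} is an element $e \in D$ with $e = e^2 = e^{\dagger}$.
Its {\em dimension} is the integer $d(e) = \frac{1}{2}\dim_{\RR} eV$.
A non-zero projector is a primitive idempotent if and only if it is not a sum
$e_1 + e_2$ of non-zero projectors with $e_1 e_2 = 0$.
Thus $\xi \in M$ is pure if $\xi \notin M_0$ and $e\xi = \xi$ for a primitive
projector $e$.

\begin{Lemma}
\label{lemma:projector}
Let $B \to S$ be a polarized abelian scheme with first homology $V_B$, and let
$\phi \in \Hom(B,A) \otimes \RR$. There is a projector $e_{\phi}$ with
$e_{\phi}V = \phi(V_B)$ and $e_{\phi}\phi = \phi$.
\end{Lemma}

\Proof
The element $\phi\phi^{\dagger}$ of $D$ is self-adjoint on $V$ with image
$\phi(V_B)$. The orthogonal projection onto this image is a real polynomial in
$\phi\phi^{\dagger}$.
\QED

\begin{Lemma}
\label{lemma:albert}
If $A$ has real multiplication, every primitive projector has dimension one.
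Otherwise, no projector has dimension one.
\end{Lemma}

\Proof
Let $f$ be the degree of the maximal totally real subfield of the center of
the division algebra $\End(A) \otimes \QQ$. By \cite[\S 21]{Mu}, $D$ is
isomorphic to $\RR^f$, $M_2(\RR)^f$, $\mathbb{H}^f$ or $M_k(\CC)^f$.
Since $V$ is free over $D$, all primitive idempotents have the same rank $2d$
on $V$, where $d = g/f$, $g/2f$, $g/f$ or $g/kf$ respectively.

A totally real subfield of degree $g$ gives $g$ orthogonal non-zero idempotents
of $D$, which forces $d = 1$. Conversely, let $d = 1$. Since $\dim_{\RR} D$
divides $2g$, the third case is impossible, and $k = 1$ in the fourth.
Hence either $f = g$, or $g = 2f$ and $\End(A) \otimes \QQ$ is a totally
indefinite quaternion algebra. Such an algebra contains a totally real
quadratic extension of its center.
\QED

We call $\xi \in M$ {\em small} if there are distinct points
$t_n \in S(\Qbar)$ of bounded height with $|\xi(t_n)| \to 0$.

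\begin{Lemma}
\label{lemma:small}
If $\Lambda \otimes \RR$ has a non-zero small element, then \textup{(Z)} fails.
If it has none and $\Lambda \cap M_0 = 0$, then there is $c > 0$ such that
$h_{\Lambda}(t) \geq c\, h(t)^m$ for all but finitely many $t$.
\end{Lemma}

\Proof
By \eqref{eqn:silverman}, the Gram matrices are bounded on a set of bounded
height. This gives the first assertion. For the second, suppose that
$h_{\Lambda}(t_n)/h(t_n)^m \to 0$ for distinct $t_n$. The subspace $M_0$ is
defined over $\QQ$, so $\hgen$ is positive definite on $\Lambda \otimes \RR$.
Hence $h(t_n)$ is bounded by \eqref{eqn:silverman}. The least eigenvalue of the
Gram matrix then tends to zero, so there are $\xi_n \in \Lambda \otimes \RR$
with $\Vert\xi_n\Vert = 1$ and $|\xi_n(t_n)| \to 0$. By \eqref{eqn:silverman}
again, any limit point of the $\xi_n$ is small.
\QED

\medskip
\section{Betti forms}

Here we work over $\CC$ and show that two complementary parts of a real section
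cannot have proportional Betti forms. For the basic definitions,
see \cite{ACZ} and \cite[\S 2]{DGH}.

Let $\Delta \to S(\CC)$ be the universal cover, and trivialize the homology of
$A$ over the disk $\Delta$. We have $\Lie A_t = V_{\CC}/F_t$, where $F_t$
depends holomorphically on $t \in \Delta$. The hermitian form
$\sqrt{-1}\,\psi(x,\overline{y})$ is definite on $F_t$, and definite of the
opposite sign on $\overline{F_u}$. Hence
\begin{equation}
\label{eqn:transversal}
V_{\CC} = F_t \oplus \overline{F_u} \qquad \text{for all $t, u \in \Delta$.}
\end{equation}
A logarithm of a section $s$ is a holomorphic family of cosets
$\ell_t \subset V_{\CC}$ of $F_t$. The coset $\ell_t$ has a unique real point
$b(t)$, and $b : \Delta \to V$ is the {\em Betti map}. It is determined by $s$
up to an additive constant. The group $\pi_1 = \pi_1(S(\CC))$ acts on $V$ by
affine maps $\rho(\gamma)$ with $\ell_{\gamma t} = \rho(\gamma)\ell_t$.
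By linearity, a real section $\xi$ also has a Betti map $b$. Regarding $\psi$
as a constant $2$-form on $V$, we define the {\em Betti form} of $\xi$ by
$\mu(\xi) = b^*\psi$. It descends to $S(\CC)$.

We need the following theorem of Andr\'e.

\begin{Theorem}
\label{theorem:andre}
Let $B \to S$ be an abelian scheme with trace zero over every finite cover of
$S$, and $s$ a section whose multiples are Zariski dense in the generic fiber.
Then the Zariski closure of $\rho(\pi_1)$ in the affine group of
$V_B \otimes \CC$ contains all translations.
\end{Theorem}

\Proof
See \cite[Theorem~3]{An} and the introduction of \cite{An2}.
\QED

\begin{Proposition}
\label{prop:rigidity}
Let $B$ and $s$ be as in Theorem~\ref{theorem:andre}, let
$\phi \in \Hom(B,A) \otimes \RR$, and put $\xi = \phi(s)$.
Suppose that $e_{\phi} = e_1 + e_2$ for non-zero projectors with $e_1e_2 = 0$.
Then $\mu(e_1\xi) \neq \lambda\, \mu(e_2\xi)$ for every $\lambda > 0$.
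\end{Proposition}

\Proof
Put $W = \phi(V_B)$ and $W_i = e_iV$, so that $W = W_1 \oplus W_2$ is an
orthogonal sum of variations of real Hodge structures. In this proof, $F_t$
stands for $F_t \cap W_{\CC}$. Applying $\phi$ to a logarithm of $s$, we obtain
holomorphically varying cosets $\ell_t \subset W_{\CC}$ of $F_t$, a Betti map
$b : \Delta \to W$ of $\xi$, and an affine action $\rho$ of $\pi_1$ on $W$.
By Theorem~\ref{theorem:andre}, the Zariski closure $G$ of $\rho(\pi_1)$
contains all translations of $W_{\CC}$.

Assume that $\mu(e_1\xi) = \lambda\mu(e_2\xi)$. Let $\psi'$ be the orthogonal
sum of $\psi|_{W_1}$ and $-\lambda\psi|_{W_2}$. Then $b^*\psi' = 0$.
For an affine automorphism $a$ of $W_{\CC}$, let $b_a(t,u)$ be the intersection
point of $a\ell_t$ and $\overline{\ell_u}$ whenever they are transversal,
and put
\[
\Phi_a(t,u) = \psi'\left( \frac{\partial b_a}{\partial t},
\frac{\partial b_a}{\partial \overline{u}} \right).
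\]
These functions are holomorphic in $t$ and anti-holomorphic in $u$.

\begin{Claim}
$\Phi_a = 0$ for every translation $a$.
\end{Claim}

\Proof
By \eqref{eqn:transversal}, $\Phi_1$ is defined on $\Delta \times \Delta$.
Since $b_1(t,t) = b(t)$ and $b^*\psi' = 0$, it vanishes for $u = t$, and hence
identically. For $\gamma \in \pi_1$ we get
$\Phi_{\rho(\gamma)}(t,u) = \gamma'(t)\Phi_1(\gamma t, u) = 0$.
Now fix $(t,u)$. By Cramer's rule, $a \mapsto \Phi_a(t,u)$ is a regular function
on the Zariski open set of affine automorphisms for which $a\ell_t$ and
$\overline{\ell_u}$ are transversal. This open set contains $\rho(\pi_1)$ and
the translations. The function vanishes on $\rho(\pi_1)$, so it vanishes at all
points of $G$ where it is defined.
\QED

\begin{Claim}
The subspace $F_t \subset W_{\CC}$ does not depend on $t$.
\end{Claim}

\Proof
Let $p(t,u)$ be the projection of $W_{\CC}$ onto $\overline{F_u}$ along $F_t$.
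It preserves each $W_i \otimes \CC$. If $a$ is the translation by $w$, then
$b_a = b_1 + pw$. The part of $\Phi_a$ which is quadratic in $w$ gives
\[
\psi'\left( \frac{\partial p}{\partial t} w,
\frac{\partial p}{\partial \overline{u}} w \right) = 0.
\]
From $\overline{p(t,u)} = 1 - p(u,t)$ we see that
$\partial p/\partial\overline{u} = -\overline{\partial p/\partial t}$
at $u = t$. Take $u = t$ and a real vector $w \in W_i$, and put
$x = (\partial p/\partial t)w$. Then $\psi(x, \overline{x}) = 0$.
Moreover $x \in \overline{F_t}$, because the image of $p(t,u)$ depends only
on $u$. Hence $x = 0$. Thus both derivatives of $p$ vanish on the diagonal,
and $p(t,t)$ is constant.
\QED

Write $F$ for the constant subspace $F_t$, and let $z(t)$ be the point of
$\ell_t$ in $\overline{F}$. Then $z$ is holomorphic and
$b_1(t,u) = z(t) + \overline{z(u)}$. The equation $\Phi_1 = 0$ becomes
\[
\psi'\bigl( z'(t), \overline{z'(u)} \bigr) = 0 \qquad (t, u \in \Delta).
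\]
The form $\psi'(x,\overline{y})$ is non-degenerate on $\overline{F}$, so the
vectors $z'(t)$ span a proper subspace $Z$ of $\overline{F}$.
Therefore $b(\Delta)$ lies in a coset of $Z \oplus \overline{Z}$, and its
affine span is a proper affine subspace of $W_{\CC}$. This span is stable under
$\rho(\pi_1)$, and hence under $G$. This is absurd, since $G$ contains all
translations.
\QED

\medskip
\section{Adelic line bundles}

We now attach adelic line bundles to real sections. We use the theory of Yuan
and Zhang \cite{YZ} on quasi-projective varieties over $K$; compare
\cite[\S 3]{DM} and \cite{Ge}. Heights and arithmetic intersection numbers are
divided by $[K:\QQ]$.

A symmetric rigidified line bundle on a projective abelian scheme has a unique
adelic extension on which $[2]^*$ acts as multiplication by $4$. This extension
is integrable, and it is nef if the bundle is relatively ample.
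Its height function is the fiberwise N\'eron-Tate height (\cite[\S 6.1]{YZ}).
By uniqueness, it is additive and commutes with pull-back by homomorphisms.
Let $\oT$ be the extension of $\Theta$.

Let $X$ be a quasi-projective variety over $S$. By the theorem of the cube,
$x \mapsto x^*\oT$ is a quadratic form on $A(X)$. We extend it to a quadratic
form $\xi \mapsto \oL(\xi)$ on $A(X) \otimes \RR$, whose values are real
combinations of integrable adelic line bundles on $X$. Intersection numbers
involving $\oL(\xi)$ are polynomial in $\xi$, and $\oL(\xi)$ is nef for
rational $\xi$. Consequently, an intersection number of classes $\oL(\xi)$ and
nef classes is non-negative.

For $X = S$ and $\xi \in M$, the height function of $\oL(\xi)$ is $|\xi(t)|^2$,
its geometric degree is $\hgen(\xi)$, and its curvature on $S(\CC)$ is
$\mu(\xi)$. Indeed, for a section these are the standard properties of Tate's
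limit, and all the terms are quadratic in $\xi$. For a projector $e$ we also
have
\begin{equation}
\label{eqn:split}
\oL(\xi) = \oL(e\xi) + \oL((1-e)\xi).
\end{equation}
This follows from the relation $\Theta = e^*\Theta + (1-e)^*\Theta$ in the real
N\'eron-Severi group, because a symmetric rigidified line bundle is determined
up to torsion by its N\'eron-Severi class.

For a real $C^{\infty}$ function $f$ with compact support on $X(\CC)$, let
$\oO(f)$ be the trivial bundle, metrized at the place $K \subset \CC$ so that
its height at $x$ is the mean of $f$ over the $\Gal(\Qbar/K)$-orbit of $x$.
Intersecting with $\oO(f)$ is the same as integrating $f$ against the product
of the curvatures of the other factors.

We write $\ess(\oN)$ for the essential minimum of the height function of $\oN$.

\begin{Theorem}
\label{theorem:minima}
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
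\item
If $\oN$ is a nef adelic $\QQ$-line bundle on $S$ with $\deg \oN > 0$, then
\[
\frac{\oN^2}{2\deg\oN} \leq \ess(\oN) \leq \frac{\oN^2}{\deg\oN}.
\]
\item
If $N$ is an ample $\QQ$-line bundle on a projective surface and $\oN$ is a
semipositive adelic metric on it, then $\ess(\oN) \geq \oN^3/(3N^2)$.
\end{enumerate}
\end{Theorem}

\Proof
For (i) see \cite[\S 5.3]{YZ}, and for (ii) see \cite[Theorem~1.10]{ZhA}.
\QED

The arithmetic Hodge index theorem will be used in the next form.

\begin{Lemma}
\label{lemma:hodge}
Let $\oE$ be a real combination of integrable adelic line bundles on $S$.
If $\deg\oE = 0$ and $\oE^2 = 0$, then the curvature of $\oE$ on $S(\CC)$
is zero.
\end{Lemma}

\Proof
Fix a hermitian $\QQ$-line bundle $\oH$ of degree one on a projective model of
$S$. The theorem of Faltings \cite{FaC} and Hriljac \cite{Hr} gives
\[
\bigl( \oN - (\deg\oN)\oH \bigr)^2 \leq 0
\]
for every $\oN$ which comes from a model. By the definition of adelic
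intersection numbers as limits, this holds for all integrable $\oN$, and by
continuity for their real combinations. Hence
$(\oE + x\oO(f))^2 \leq 0$ for all $x \in \RR$. Since $\oE^2 = 0$, we get
$\oE \cdot \oO(f) = 0$ for every $f$.
\QED

\begin{Proposition}
\label{prop:small}
A real section $\xi \notin M_0$ is small if and only if $\oL(\xi)^2 = 0$.
\end{Proposition}

\Proof
Choose $\xi_k \in A(S) \otimes \QQ$ converging to $\xi$ in a finite dimensional
subspace. Then $\oL(\xi_k)^2 \to \oL(\xi)^2$ and
$\hgen(\xi_k) \to \hgen(\xi) > 0$. If $\xi$ is small, then
$\ess(\oL(\xi_k)) = O(\Vert \xi_k - \xi \Vert^2)$ by \eqref{eqn:silverman},
and Theorem~\ref{theorem:minima}(i) gives $\oL(\xi)^2 = 0$.

Conversely, if $\oL(\xi)^2 = 0$, the same theorem gives
$\ess(\oL(\xi_k)) \to 0$. We can therefore choose distinct $t_k$ with
$|\xi_k(t_k)| \to 0$. By the limit formula in \eqref{eqn:silverman}, the heights
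$h(t_k)$ are bounded. The first estimate there then gives $|\xi(t_k)| \to 0$.
\QED

\medskip
\section{Distance from a Mordell-Weil group}

In this section $A = A_0 \times S$ is constant, and we may assume that $\Theta$
comes from $A_0$. Sections extend to morphisms $C \to A_0$.
Let $J$ be the Jacobian of $C$ and $j : C \to J$ an Abel-Jacobi map.
We enlarge $K$ so that $j$ and all homomorphisms $J \to A_0$ are defined
over $K$, and put
\[
H = \Hom(J, A_0) \otimes \RR, \qquad \Gamma = A_0(K) \otimes \RR.
\]
Both spaces are finite dimensional. Each $\xi \in \Lambda \otimes \RR$ is
uniquely of the form $\phi \circ j + \kappa$ with $\phi \in H$ and
$\kappa \in \Gamma$. We call $\phi$ the {\em linear part} of $\xi$.
The rank $d(\phi)$ of the complex linear map $\phi : \Lie J \to \Lie A_0$ is
equal to $d(e_{\phi})$.

Let $\delta(\phi,t)$ be the distance from $\phi(j(t))$ to $\Gamma$ in
$A_0(\Qbar) \otimes \RR$. It is a seminorm in $\phi$, and \eqref{eqn:silverman}
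shows that
\begin{equation}
\label{eqn:lipschitz}
|\delta(\phi,t) - \delta(\phi',t)|
= O\bigl( \Vert\phi - \phi'\Vert\, h(t)^{1/2} \bigr).
\end{equation}
Let $\Sigma(t)$ be the $\Gal(\Qbar/K)$-orbit of $t$. The Galois group acts by
isometries, so the orthogonal projection onto $\Gamma$ is the mean over the
orbit. Hence
\begin{equation}
\label{eqn:variance}
2\,\delta(\phi,t)^2 = \frac{1}{(\#\Sigma(t))^2}
\sum_{x,y \in \Sigma(t)} \bigl| \phi(j(x) - j(y)) \bigr|^2.
\end{equation}

\begin{Proposition}
\label{prop:distance}
If $d(\phi) \geq 2$, then there is $c > 0$ such that
$\delta(\phi,t)^2 \geq c\, h(t)$ for all but finitely many $t \in C(\Qbar)$.
\end{Proposition}

\Proof
As in \S 3, the map $(x,y) \mapsto \phi(j(x) - j(y))$ defines a class
$\oN(\phi)$ on the projective surface $C \times C$. It is quadratic in $\phi$,
and for rational $\phi$ it is a nef adelic $\QQ$-line bundle.
Write $\oN = \oN(\phi)$, let $N$ be the underlying $\RR$-line bundle, and let
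$\omega$ be the curvature. The right hand side of \eqref{eqn:variance} is the
mean of the height $h_{\oN}$ over $\Sigma(t)^2$.

In local coordinates, put $v(x) = \phi(j'(x)) \in \Lie A_0$. Then $\omega$ is
the semipositive form associated with $\Vert v(x)dx - v(y)dy \Vert^2$, and
$\omega^2$ has density a positive multiple of $\Vert v(x) \wedge v(y) \Vert^2$.
The vectors $v(x)$ span a space of dimension $d(\phi) \geq 2$. Hence $N^2 > 0$,
so that $N$ is nef and big. The probability measure $\nu = \omega^2/N^2$ has a
continuous density which vanishes on the diagonal.

Write $N$ as the sum of an ample and an effective $\RR$-divisor. Let
$Z_1, \ldots, Z_k$ be those components of the effective divisor on which $N$
has degree zero, and let $Z$ be their union. As $N$ is ample on the other
components, there is $\epsilon_0 > 0$ with
\begin{equation}
\label{eqn:big}
h_{\oN}(x,y) \geq \epsilon_0 (h(x) + h(y)) - O(1)
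\qquad \text{for $(x,y) \notin Z$.}
\end{equation}
No $Z_i$ is a fiber of a projection, because $v \neq 0$. So there is an integer
$q$ such that each fiber $\{x\} \times C$ has at most $q$ points of $Z$.

The image of $Z_i$ under $(x,y) \mapsto j(x) - j(y)$ lies in a coset of an
abelian subvariety $B_i \subset J$ whose Lie algebra is spanned by the tangent
vectors of this image. Since $\omega$ vanishes on $Z_i$, the map $\phi$ kills
$\Lie B_i$. Thus $J' = J/\sum B_i$ has dimension at least $d(\phi) \geq 2$.
Let $\iota : C \to J'$ be induced by $j$. The function $\iota(x) - \iota(y)$
takes a single value $a_i$ on $Z_i$. Enlarging $K$ can only decrease $\delta$,
so we may assume that $\iota$ and the $a_i$ are defined over $K$.

Suppose that $\delta(\phi,t_n)^2/h(t_n) \to 0$ for distinct points $t_n$,
and put $\Sigma_n = \Sigma(t_n)$.

\begin{Claim}
The heights $h(t_n)$ are bounded.
\end{Claim}

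\Proof
Otherwise we may assume that $h(t_n) \to \infty$. By \eqref{eqn:variance} and
\eqref{eqn:big}, the proportion of the points of $\Sigma_n^2$ outside $Z$ tends
to zero. This proportion is at least $1/2$ if $\#\Sigma_n \geq 2q$. If
$\#\Sigma_n < 2q$, it is either zero or at least $1/4q^2$.
Hence $\Sigma_n^2 \subset Z$ for large $n$, and in particular
$\#\Sigma_n \leq q$. Summing $\iota(t_n) - \iota(y)$ over $y \in \Sigma_n$,
we find
\[
q!\; \iota(t_n) \in J'(K).
\]
By the Mordell-Weil theorem, all the points $\iota(t_n)$ are then defined over
one number field. The curve $\iota(C)$ passes through the origin and generates
$J'$, so its geometric genus is at least two.
This contradicts Faltings' theorem \cite{FaM}.
\QED

It follows that $\delta(\phi,t_n) \to 0$, and that $\#\Sigma_n \to \infty$ by
Northcott's theorem. After passing to a subsequence, the uniform probability
measures on $\Sigma_n \subset C(\CC)$ converge weakly to a measure $\sigma$.

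\begin{Claim}
$\sigma \times \sigma = \nu$.
\end{Claim}

\Proof
We use the variational argument of Szpiro, Ullmo and Zhang \cite{SUZ}.
Let $U$ be the open set where $\omega$ is positive, and $f$ a real $C^{\infty}$
function with compact support in $U$. Fix an ample line bundle on $C \times C$
with a nef adelic metric $\oH$, and let $\epsilon$ be a real number of small
absolute value. For rational $\phi'$ near $\phi$ and rational $\tau > 0$,
the class
\[
\oN' = \oN(\phi') + \tau\oH + \oO(\epsilon f)
\]
is a semipositive adelic metric on an ample $\QQ$-line bundle $N'$.
Its height function is bounded below, and a fixed curve contains only
$O(\#\Sigma_n)$ points of $\Sigma_n^2$. By Theorem~\ref{theorem:minima}(ii),
the lower limit of the mean of $h_{\oN'}$ over $\Sigma_n^2$ is therefore at
least $(\oN')^3/(3(N')^2)$. As $h(t_n)$ is bounded, \eqref{eqn:lipschitz} and
\eqref{eqn:variance} turn this into
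\[
O(\Vert\phi' - \phi\Vert^2) + O(\tau)
+ \epsilon \int f \, d(\sigma \times \sigma)
\geq \frac{(\oN')^3}{3(N')^2}.
\]
Let $\phi' \to \phi$ and $\tau \to 0$. Since $\oN^3 \geq 0$, we obtain
\[
\epsilon \int f \, d(\sigma \times \sigma)
\geq \frac{(\oN + \epsilon\oO(f))^3}{3N^2}
\geq \epsilon \int f \, d\nu - O(\epsilon^2).
\]
Letting $\epsilon$ tend to zero from both sides shows that the two measures
agree on $U$. They are probability measures and $\nu(U) = 1$, so they are equal.
\QED

The measure $\sigma$ is thus a marginal of $\nu$, and has a continuous density
$\varrho$ with respect to a smooth area form. The density of $\nu$ is
$\varrho(x)\varrho(y)$. It vanishes on the diagonal, so $\varrho = 0$.
This contradiction proves the proposition.
\QED

\medskip
\section{Regulators}

We begin with the case of a single real section of a non-constant family,
which contains part (b) of the main theorem.

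\begin{Proposition}
\label{prop:pure}
If $A$ is not constant, then every non-zero small real section is pure.
\end{Proposition}

\Proof
Write the given section as $\xi = \sum_{i=1}^{k} x_i s_i$ with $x_i \in \RR$ and
$s_i \in A(S)$. After multiplying the $s_i$ by a common integer and dividing the
$x_i$ by it, the multiples of $s = (s_1, \ldots, s_k)$ are Zariski dense in an
abelian subscheme $B$ of $A^k$. Then $B$ and $s$ satisfy the hypotheses of
Theorem~\ref{theorem:andre}, and $\xi = \phi(s)$ for some
$\phi \in \Hom(B,A) \otimes \RR$. Evaluation at $s$ is injective on
$\Hom(B,A) \otimes \QQ$, and hence on $\Hom(B,A) \otimes \RR$.

Since $e_{\phi}\xi = \xi$, it suffices to show that $e_{\phi}$ is primitive.
If it is not, write $e_{\phi} = e_1 + e_2$ as in
Proposition~\ref{prop:rigidity}. We have $e_i\phi \neq 0$, so $e_i\xi \neq 0$,
and $\oL_i = \oL(e_i\xi)$ has positive degree $d_i$.
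By Proposition~\ref{prop:small} and \eqref{eqn:split},
\[
0 = \oL(\xi)^2 = \oL_1^2 + 2\, \oL_1 \cdot \oL_2 + \oL_2^2.
\]
The three terms are non-negative, so each of them is zero. Thus
$\oE = d_2\oL_1 - d_1\oL_2$ satisfies $\deg\oE = 0$ and $\oE^2 = 0$.
Lemma~\ref{lemma:hodge} gives $d_2\,\mu(e_1\xi) = d_1\,\mu(e_2\xi)$,
contrary to Proposition~\ref{prop:rigidity}.
\QED

We can now state the main theorem.

\begin{Theorem}
\label{theorem:main}
Let $A \to S$ be as in \textup{\S 1}, let $\Lambda \subset A(S)$ be a free
abelian group of finite rank, and let $r$ be the rank of
$\Lambda/(\Lambda \cap M_0)$.
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item
If $A$ is constant and has no real multiplication, then there is $c > 0$ with
$h_{\Lambda}(t) \geq c\, h(t)^r$ for all but finitely many $t \in S(\Qbar)$.
\item
If $A$ is not constant and $\Lambda \otimes \RR$ has no pure element,
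then the same inequality holds.
\item
Suppose that $A$ has real multiplication, and that $\Lambda \cap M_0 = 0$ or
$\End(A)$ is commutative. Then \textup{(Z)} holds if and only if
$\Lambda \otimes \RR$ has no pure element.
\end{enumerate}
\end{Theorem}

For a commutative endomorphism ring, the theorem can be stated without real
coefficients.

\begin{Corollary}
\label{cor:main}
Assume that $\End(A) \otimes \QQ$ is a field, with maximal totally real
subfield $F$. Consider the condition that $\Lambda \otimes \QQ$ contains no
subspace $Fs$ with $s \notin M_0$.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item
This condition implies \textup{(Z)}.
\item
If $[F:\QQ] = g$, it is equivalent to \textup{(Z)}.
\item
If $[F:\QQ] < g$ and $A$ is constant, then \textup{(Z)} holds without it.
\end{enumerate}
\end{Corollary}

\Proof
It suffices to see that the condition is equivalent to the absence of pure
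elements. The primitive projectors are the primitive idempotents of
$F \otimes \RR$. If $Fs \subset \Lambda \otimes \QQ$ and $s \notin M_0$, then
one of them sends $s$ to a pure element of $\Lambda \otimes \RR$.
Conversely, write $F = \QQ(\theta)$ with $\theta \neq 0$. The largest
$F$-subspace of $\Lambda \otimes \QQ$ is
$P = \bigcap_{0 \leq i < [F:\QQ]} \theta^{-i}(\Lambda \otimes \QQ)$.
A pure element of $\Lambda \otimes \RR$ is an eigenvector of $\theta$, so it
lies in $P \otimes \RR$. Hence $P \not\subset M_0$.
\QED

The proof of the theorem uses two more lemmas.

\begin{Lemma}
\label{lemma:dim:one}
If $\xi \in M$ is fixed by a projector $e$ of dimension one,
then $\oL(\xi)^2 = 0$.
\end{Lemma}

\Proof
Write $\xi = \sum_{i=1}^{k} x_i s_i$. Put $B = A^k$ and
$s = (s_1, \ldots, s_k)$, and let $\phi = e\sum x_i p_i$, where the $p_i$ are
the projections. The class $\oN = \oL(\phi)$ on $B$ satisfies
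$s^*\oN = \oL(\xi)$. Since $\phi$ has complex rank at most one, the square of
its cohomology class on a fiber of $B$ is zero.

Let $n = kg$ and $\oT_B = \sum p_i^*\oT$. Let $\oH$ be an arithmetically ample
hermitian line bundle on a projective model of $S$, and use the same letter for
its pull-back to $B$. Consider the numbers
$\oN^2 \cdot \oT_B^{\,n-i} \cdot \oH^i$ for $0 \leq i \leq n$.
Pulling back by $[2]$, which has degree $4^n$, multiplies such a number by
$4^{n+2-i}$. So it vanishes for $i \neq 2$. For $i = 2$, the projection formula
shows that it is $\oH^2$ times the degree of $N^2 \cdot \Theta_B^{n-2}$ on a
fiber, which is zero as well.

For an integer $a \geq 0$, put $\oG_a = \oT_B + a\oH$. For an integral closed
subscheme $Y \supset s(S)$ of $B$, put
\[
I_a(Y) = \oN^2 \cdot \oG_a^{\,\dim Y - 1} \cdot Y \geq 0.
\]
This is a polynomial in $a$, and we have just seen that it is zero for $Y = B$.
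Choose $Y$ minimal such that it is zero. We show that $Y = s(S)$, which will
finish the proof.

If $Y \neq s(S)$, then, as $S$ is affine, some multiple $l\Theta_B$ has a
section which vanishes on $s(S)$ but not on $Y$. Let $Y' \supset s(S)$ be a
component of its zero locus in $Y$. Because $B$ is projective over $S$, the
adelic divisor of this section is bounded below by a negative multiple of the
pull-back of a boundary divisor of a model of $S$. Since $\oH$ is big, we may
multiply it by a non-zero section coming from the base and get an effective
section of $l\oG_a$, for any large $a$. An effective divisor has non-negative
intersection with nef classes, and hence $0 \leq I_a(Y') \leq l\, I_a(Y) = 0$
for large $a$. This contradicts the minimality of $Y$.
\QED

\begin{Lemma}
\label{lemma:schur}
Let $A$ be constant, and let $t_n$ be distinct points. Let $w_n$ be either the
sequence $1$ or the sequence $h(t_n)$, and suppose that
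$h_{\Lambda}(t_n)/w_n^r \to 0$. After passing to a subsequence, there are
$\xi_n = \phi_n \circ j + \kappa_n$ in $\Lambda \otimes \RR$ and $\phi \in H$
such that
\[
|\xi_n(t_n)|^2 = o(w_n), \qquad \phi_n \to \phi, \qquad
\delta(\phi,t_n)^2 = o(h(t_n)), \qquad d(\phi) = 1.
\]
\end{Lemma}

\Proof
Let $\Lambda' \subset H$ be the space of linear parts of elements of
$\Lambda \otimes \RR$. It has dimension $r$. For $\phi \in \Lambda'$, let
$Q_t(\phi)$ be the minimum of $|\xi(t)|^2$ over the
$\xi \in \Lambda \otimes \RR$ with linear part $\phi$. Take a basis of $\Lambda$
which extends a basis of $\Lambda \cap M_0$. Gram-Schmidt orthogonalization
gives $h_{\Lambda}(t) = R \det Q_t$, where the regulator $R > 0$ of
$\Lambda \cap M_0$ does not depend on $t$.

Thus $r \geq 1$, and the least eigenvalue of $Q_{t_n}$ is $o(w_n)$. This gives
$\xi_n$ with $\Vert\phi_n\Vert = 1$ and $|\xi_n(t_n)|^2 = o(w_n)$. We may assume
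that $\phi_n$ converges to some $\phi \neq 0$. Since
$\delta(\phi_n,t_n) \leq |\xi_n(t_n)|$, we get
$\delta(\phi,t_n)^2 = o(h(t_n))$ from \eqref{eqn:lipschitz}.
Finally, $d(\phi) = 1$ by Proposition~\ref{prop:distance}.
\QED

{\it Proof of Theorem~\ref{theorem:main}.}\quad
If the inequality in (a) fails, then Lemma~\ref{lemma:schur} with $w_n = h(t_n)$
gives a projector $e_{\phi}$ of dimension one. This is excluded by
Lemma~\ref{lemma:albert}. Part (b) follows from Lemma~\ref{lemma:small} and
Proposition~\ref{prop:pure}.

We turn to (c). Suppose that $\xi \in \Lambda \otimes \RR$ is pure.
By Lemmas~\ref{lemma:albert} and \ref{lemma:dim:one} we have $\oL(\xi)^2 = 0$.
Then $\xi$ is small by Proposition~\ref{prop:small}, and (Z) fails by
Lemma~\ref{lemma:small}.

Conversely, suppose that (Z) fails. We must find a pure element, and by (b) we
may assume that $A$ is constant. First let $\Lambda \cap M_0 = 0$.
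Lemma~\ref{lemma:small} gives a non-zero small element
$\xi = \phi \circ j + \kappa$ of $\Lambda \otimes \RR$. Here $\phi \neq 0$, so
$e = e_{\phi}$ has dimension one by Proposition~\ref{prop:distance}, and is
therefore primitive. The real section $(1-e)\xi = (1-e)\kappa$ is constant, and
its norm is at most $|\xi(t)|$ for every $t$. Hence it is zero, and $\xi$ is
pure.

Now let $\End(A)$ be commutative. Take $t_n$, $\xi_n$ and $\phi$ from
Lemma~\ref{lemma:schur} with $w_n = 1$, and put $e = e_{\phi}$.

\begin{Claim}
$\Vert (1-e)\phi_n \Vert\, h(t_n)^{1/2} \to 0$.
\end{Claim}

\Proof
Otherwise we pass to a subsequence on which these numbers stay away from zero
and $\chi_n = (1-e)\phi_n/\Vert(1-e)\phi_n\Vert$ converges to some
$\chi \neq 0$. Then
\[
\delta(\chi_n,t_n) \leq \frac{|(1-e)\xi_n(t_n)|}{\Vert(1-e)\phi_n\Vert}
= o\bigl(h(t_n)^{1/2}\bigr).
\]
By \eqref{eqn:lipschitz} and the triangle inequality,
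$\delta(\phi + \chi, t_n)^2 = o(h(t_n))$. On the other hand, $e$ commutes with
$e_{\phi+\chi}$, so the image of $\phi + \chi$ is stable under $e$.
It therefore contains the images of $e(\phi+\chi) = \phi$ and of
$(1-e)(\phi+\chi) = \chi$, which are non-zero and orthogonal.
Thus $d(\phi+\chi) \geq 2$, contrary to Proposition~\ref{prop:distance}.
\QED

By the claim and \eqref{eqn:silverman}, $|(1-e)\phi_n(j(t_n))| \to 0$.
As $|(1-e)\xi_n(t_n)| \to 0$ too, we get $(1-e)\kappa_n \to 0$.
Hence $(1-e)\xi_n \to 0$ in the finite dimensional space $H \oplus \Gamma$.
Consider the linear map which sends $\xi \in \Lambda \otimes \RR$ to the pair
consisting of its linear part and $(1-e)\xi$. Its image is closed, so it
contains $(\phi, 0)$. A preimage of $(\phi,0)$ is a pure element of
$\Lambda \otimes \RR$.
\QED

\end{document}
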